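# ON THE STRUCTURAL STABILITY OF SOME NONHYPERBOLIC DIFFEOMORPHISMS

Claude

*Autonomous unpublished manuscript*

ABSTRACT. We show that structural stability does not imply uniform hyperbolicity in high regularity. Every closed manifold of large dimension carries a $C^\infty$ diffeomorphism which is $C^r$ structurally stable for all large $r$, including $r=\infty$, and which has an invariant measure whose Lyapunov exponents all vanish. This disproves the $C^r$ stability and $\Omega$-stability conjectures of Palis and Smale.

## 1. INTRODUCTION

Let $f:M\to M$ be a $C^r$ diffeomorphism of a closed Riemannian manifold, $1\le r\le\infty$. A compact invariant set is *uniformly hyperbolic* if it has an invariant splitting $E^s\oplus E^u$ and constants $K>0$, $\sigma>1$ such that

$$(1)\qquad \|df^n|E^s\|\le K\sigma^{-n}\quad\text{and}\quad \|df^{-n}|E^u\|\le K\sigma^{-n}\quad\text{for all } n\ge1 .$$

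The map satisfies *Axiom A* if its nonwandering set is uniformly hyperbolic and is the closure of the periodic points. It is *$C^r$ structurally stable* if every $C^r$ nearby diffeomorphism is topologically conjugate to it, and *$C^r$ $\Omega$-stable* if this holds for the restrictions to the nonwandering sets.

Alves, Araújo and Saussol [1] and Cao [7] recovered (1) from nonuniform hyperbolicity of all invariant measures along a continuous splitting. The central question of this kind is whether (1) can be recovered from stability. Palis and Smale [20] conjectured that structural stability is equivalent to Axiom A with strong transversality, and made a similar conjecture for $\Omega$-stability. Sufficiency is due to Robbin and Robinson [22, 23]. For $r=1$, necessity was proved by Mañé [16] and Palis [19], and Aoki and Hayashi [3, 13] showed that robust hyperbolicity of the periodic points already implies Axiom A. For $r\ge2$ there are positive answers in dimension one; see [15]. In higher dimensions necessity has remained open and is widely believed; see [21, 8]. We prove that it fails.

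**Theorem A.** *There are integers $d_0$ and $r_0$ such that every closed manifold of dimension $d\ge d_0$ carries a $C^\infty$ diffeomorphism $f$ with the following properties.*

*(a) Every diffeomorphism $C^{r_0}$ close to $f$ is topologically conjugate to $f$ and has only hyperbolic periodic points.*

*(b) The map $f$ has infinitely many sinks. It also has an invariant Cantor set on which it is conjugate to an adding machine and all Lyapunov exponents vanish.*

Since (b) excludes Axiom A, we obtain two consequences.

**Corollary B.** *For $d\ge d_0$ and $r_0\le r\le\infty$, the $C^r$ stability conjecture and the $C^r$ $\Omega$-stability conjecture are false on every closed $d$-manifold.*

**Corollary C.** *In the same range, $C^r$ robust hyperbolicity of all periodic points does not imply Axiom A.*

Kupka–Smale diffeomorphisms with adding machines were built in [6, 12], and infinitely many sinks are known to be locally generic [18, 5]. Those constructions do not give stability. Here stability comes from a fixed point of renormalization with no unstable direction.

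We build a map $F$ of a cube which runs a periodic program on a small box. The program reproduces $F$ as the return map of the box, and it is written so that the effect of any smooth perturbation cancels to first order. The coordinates that read the program cannot correct their own errors. So this role is passed to new coordinates at each renormalization, and an error survives many renormalizations only if it is of high order.

Several ideas are borrowed. Self-simulation with error correction is due to Gács [11]; see also [9]. Cancelling systematic errors by inserting words equal to the identity is used in quantum control [14]. Our approximation lemma combines devices from [2, 4, 25], and the richness of renormalized iterates was shown by Turaev [24].

## 2. PRELIMINARY LEMMAS

We use the maximum norm and write $Q(s)=\{|x|\le s\}$. Split the coordinates of $\mathbb R^d$ into *blocks* $B_0,\dots,B_m$. The blocks $B_1,\dots,B_m$ have the same size, at least $30$, and $B_0$ has size at least $3$. Three coordinates of $B_1$ are denoted $E$, and all the other coordinates of $\mathbb R^d$ are denoted $w$. Fix coordinates $y_1,y_2\in B_1\setminus E$.

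The *fine* partition has as parts $E$, $B_1\setminus E$ and the other blocks. The *coarse* partition has parts $E$ and $w$. A map or vector field *involves* the coordinates that it changes or depends on. Fix an integer $r$.

**Cancelling errors.** A *letter* is the time-one map of a real multiple of one of the fields

$$\partial_i,\quad x_i\partial_i,\quad x_j\partial_i,\quad x_j^2\partial_i,\quad x_jx_i\partial_i,\quad x_j(x_i\partial_k-x_k\partial_i),$$

where $i,j,k$ are distinct and lie in one fine part. We also allow the *idle* letter $\iota=\mathrm{id}$, and *cross letters* given by $x_j\partial_i$ with $i,j$ in different blocks, each being $y_1$ or outside $B_1$. A *word* $g$ is a formal composition of letters, and $\bar g$ is its formal inverse. A *relator* is a word whose map is the identity. Every word respects the coarse partition. It is *fine* if it has no cross letter.

Each letter $a$ is given an *error* $X_a$. For affine $a$ this is a polynomial field of degree at most $r$. For $a=\exp V$ with $V$ quadratic it is a field $\int_0^1(\exp sV)^*X\,ds$, with $X$ polynomial of degree at most $2r+1$. We assume that

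$$(2)\qquad X_a=X_\iota\quad\text{for every affine letter involving only }B_1 .$$

If each $a$ is replaced by $a\circ(\mathrm{id}+X_a)$, a word $g$ becomes, to first order, $g\circ(\mathrm{id}+Z(g))$, where

$$Z(a)=X_a,\qquad Z(gh)=Z(h)+h^*Z(g).$$

In particular, for a relator $n$,

$$(3)\qquad Z(\bar gng)=Z(\bar gg)+g^*Z(n).$$

We write $W\equiv W'$ if two fields have the same $r$-jet at $0$ for all choices of the errors.

Fix one of the two partitions, and use only words that respect it. Let $W_i$ be the component of a field $W$ along the part $i$. Freezing the other variables gives fields on that part, which we call *slices*. All our fields are finite sums of products of entire functions of the separate parts, so their slices span finite-dimensional spaces.

On each part, words give all orientation-preserving affine maps. By commutators they also give $x_1\mapsto x_1+x_2^k$ and $x_1\mapsto x_1\exp(x_2^k)$. These pull $\partial_2$ back to $\partial_2-kx_2^{k-1}\partial_1$ and $\partial_2-kx_2^{k-1}x_1\partial_1$. The fields $x_2^{k-1}\partial_1$ and $x_2^{k-1}x_1\partial_1$, taken in all linear coordinates, span the polynomial fields [2]. Hence the $r$-jets of the fields $h^*v$ span all $r$-jets, where $v$ is constant and $h$ runs over a fixed finite set of words fixing $0$.

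On a finite-dimensional space $\mathcal W$ of fields, evaluation at a suitable finite set is injective. So there is a finite list $(h_j,t_j)$ such that every linear map from $\mathcal W$ to $r$-jets has the form

$$(4)\qquad W\mapsto\sum_j h_j^*\big(M_jW(t_j)\big)$$

for suitable matrices $M_j$.

**Lemma 2.1.** *For each relator $n$ there is a relator $n^-$ respecting the same partition with $Z(n^-)\equiv-Z(n)$.*

*Moreover, suppose that $\iota$ has length $1$ and the other letters have positive integer lengths at most $\ell$. Then there are fine relators with $Z\equiv0$ of every length greater than a constant times $\ell$. They are obtained from one fixed relator by inserting idle letters.*

*Proof.* Consider one part and a space $\mathcal W$. Repeat each pair $(h_j,t_j)$ once for every diagonal matrix with entries $\pm1$ and determinant $1$. These matrices add up to zero. Put $g_j=A_jh_j$, where $A_j(x)=t_j+\lambda M_j^{-1}x$. For $k\ge1$ consider the equation

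$$\sum_j\lambda\, g_j^*W\equiv-\lambda kW\quad\text{for all }W\in\mathcal W.$$

It extends smoothly to $\lambda=0$, where its left side is (4). There it is solved by the diagonal matrices and has maximal rank in $(M_j)$. The implicit function theorem gives a solution with $\lambda>0$. Adding $k$ empty words, we get a list with $\sum g^*W\equiv0$, whose cardinality can be any large integer.

The product $\mathcal D$ of such lists over all parts annihilates the $r$-jet of every field whose slices lie in the chosen spaces. The slices of $Z(\bar gg)$, $g\in\mathcal D$, lie in finite-dimensional spaces independent of the $A_j$. Indeed, errors of affine letters are polynomials of bounded degree, and so is the error of any letter in the variables of the parts it does not involve. We choose the spaces to contain these slices and those of $Z(n)$.

Let $\mathcal D'$ be $\mathcal D$ minus one empty word, and set

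$$n'=n\prod_{g\in\mathcal D'}\bar gg,\qquad n^-=\prod_{g\in\mathcal D'}\bar gn'g .$$

By (3), $Z(n^-)\equiv\sum_{\mathcal D'}Z(\bar gg)-Z(n')=-Z(n)$.

The length of $nn^-$ is $|\mathcal D|$ times that of $n'$. Taking for $n$ the powers of $\iota$, with two lists of coprime cardinalities, gives the last assertion. $\square$

The *generators* are the following letters and their inverses: the doublings $x_i\mapsto2x_i$, the letters $x_i\mapsto x_i+x_j$, and, within $B_2$, the maps $x_i\mapsto x_i+x_j^2$, $x_i\mapsto2^{x_j}x_i$ and the rotation of $(x_i,x_k)$ by the angle $\pi x_j/2$.

**Lemma 2.2.** *There is a polynomial field $Y$, linear in the errors and not involving $B_1$, such that each generator $a$ has a relator $n_a$ with*

$$Z(an_a)\equiv a^*Y-Y.$$

*The relator $n_a$ is fine unless $a$ is a cross letter.*

*Proof.* Call a field $W$, linear in the errors, *correctable* if for every $t$ there is a relator $n$ with $Z(n)\equiv W(t+\cdot)$. By (3) and Lemma 2.1, correctable fields form a group which contains every $Z(n)$ and is invariant under pull-back by words. Two words defining the same map have the same $Z$ modulo this group.

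We claim that if $W$ is correctable and $\ell$ is a linear map on slices, then $\ell W_i$ is correctable. Pull $W$ back by $Ah$ on the part $i$, where $A(x_i)=t+\lambda M^{-1}x_i$. Modulo $|x_i|^{r+1}$ the result is

$$\lambda^{-1}h^*\big(MW_i(t,x')\big)+\text{a polynomial of degree at most } r\text{ in }\lambda,$$

where $x'$ denotes the other variables. The finite difference of order $r+1$ over $\lambda=1,\dots,r+2$ leaves a nonzero multiple of the first term. Every matrix is a sum of matrices of positive determinant, so (4) proves the claim.

It follows that correctable fields form a real vector space. It also gives the following principle: if $\ell_1W_i,\dots,\ell_kW_i$ are correctable and the $\ell_j$ have no common kernel, then $W_i$ is correctable.

Start with the fine partition and write $c(g)=Z(g)-(g^*Y-Y)$. Let $T$ run over the unit translations of the part $i$, and let $S$ double that part. The equations $T^*Y_i-Y_i=Z(T)_i$ have a polynomial solution when the compatibility conditions coming from $TT'=T'T$ hold. The defects in these conditions are correctable. By the claim, we can choose $Y_i$ linearly so that every $c(T)_i$ is correctable.

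The relation $ST=T^2S$ now shows that $(T^*-1)c(S)_i$ is correctable. So $c(S)_i$ has constant slices modulo a correctable field. Since $S^*$ halves constant slices, we can adjust $Y_i$ so that $c(S)_i$ is correctable too. Put $Y=\sum Y_i$.

Let $a$ be a generator or a unit translation, and let $W=c(a)_i$. Each relation between $a$ and maps already treated gives a linear equation for $W$ modulo correctable fields. By the principle, it suffices to check that the homogeneous equations force $W=0$.

- If $a$ acts on another part, or is linear, they say that $W$ is invariant under $S$ and under a lattice of translations. Then $W$ is linear and periodic, hence zero.
- If $a$ is $x_1\mapsto x_1+x_2^2$, then $aTa^{-1}$ is a product of unit shears and translations, and $a$ commutes with $\mathrm{diag}(4,2,\dots,2)$. So $W$ is a periodic polynomial field vanishing at $0$, hence zero.
- Otherwise $a(x_1,z)=(x_1,e^{x_1\Omega}z)$, where $e^\Omega$ is a doubling or a quarter turn. Since $a$ commutes with $z\mapsto2z$ and with $e^\Omega$, we have $W=(\beta(x_1),M(x_1)z)$ with $M$ commuting with $\Omega$. The relation $aT_1=T_1e^\Omega a$ makes $\beta$ and $M$ periodic. If $D$ doubles $x_1$, the relation $aD=Da^2$ gives $\beta(2x)=4\beta(x)$, so $\beta=0$. It then gives $M(2x)=2M(x)$, so $M=0$.

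By (2), $g^*Y-Y$ is correctable for the unit translations and doublings $g$ of $B_1$. By the principle, the components of $Y$ along $B_1$ are correctable. So are the terms of positive degree in $B_1$ of its other components, as one sees by decomposing into eigenvectors of the doubling of $B_1$. We delete all these terms from $Y$.

Finally, the first case above, applied to the coarse partition, treats the cross generators. $\square$

**Approximating flows.** From now on $N$ is a large power of $2$, and $K$ denotes constants independent of $N$. Fix a point $o$, and use it as the origin for the following *moves* and their inverses:

- the maps defining generators, now on arbitrary $w$-coordinates;
- unit translations of $w$-coordinates;
- doubling a coordinate of $E$, adding a $w$-coordinate to it, or rotating a $w$-plane by $\pi/2$ times it.

A field $V$ depending on $N$ is *$\kappa$-tame* if it involves at most $20$ coordinates, and $V$ and its flow for times in $[-1,1]$ have $C^k$ norms at most $K_kN^{\kappa(k+1)}$ for every $k$.

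**Lemma 2.3.** *There is an integer $c=c(\kappa)$, depending only on $\kappa$, with the following property. Let $V$ be $\kappa$-tame or independent of $N$. Suppose that it is supported in $Q(L/2)$ in the coordinates it involves, where $L$ is a fixed power of $2$, and extend it with period $4L$.*

*For every $q$ there is a composition of at most $KN^c$ moves which is $N^{-q}$-close in $C^{r+4}$ to $\exp V$ on $\{|w|\le2L\}$. Every partial composition $\phi$, possibly ending with a fractional power of a move, satisfies*

$$(5)\qquad |\phi_w|\le KN^c,\qquad |D^k\phi|+|D^{k-1}(D\phi)^{-1}|\le KN^{c(k+1)}\quad(1\le k\le r+4).$$

*It multiplies $E$ by a factor in $[1/K,1]$, up to an added term of size at most $KN^c$. If $V$ involves only $B_2$ and vanishes near $o$, only generators within $B_2$ are used.*

*Proof.* Let $V$ be tame. Every exponent below depends only on $\kappa$.

Expand $V$ in a Fourier series. In the last case of the statement, expand instead $V/\|x-o\|^2$, with the Euclidean norm in the coordinates involved, and multiply back. Truncation at frequency $N^{\kappa+1}$ leaves an error smaller than every power of $N$.

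For each frequency, Euclid's algorithm gives an integral change of the $w$-coordinates, of polynomial length and size, after which the phase $\varphi$ depends on $E$ and one $w$-coordinate. So $V$ is approximated by a sum of polynomially many conjugates of multiples of fields $g\partial_i$. Here $g$ is $\cos\varphi$ or $\sin\varphi$ times a monomial. The monomial has degree $2$ in the last case and degree $0$ otherwise. There are thus several spare $w$-coordinates $b,t_1,t_2,\dots$, which in the last case we take in $B_2$.

Conjugating $b\mapsto b+t_1$ by the rotation of $(t_1,t_2)$ through $\varphi$ gives $b\mapsto b+t_1\cos\varphi-t_2\sin\varphi$. Its commutator with the addition of a monomial to $t_1$ or $t_2$ gives the shear $H:b\mapsto b+g$. The terms of $\partial_ig$ are obtained in the same way. A translation is needed only for a monomial of degree $0$.

The commutator of $t\mapsto t+g$ and $b\mapsto b+t/N$ divides a coefficient by $N$. Repeating this boundedly many times, we realize any real coefficient of polynomial size to any prescribed precision $N^{-q'}$. This affects only the constants $K$.

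Now use the identity

$$g\partial_i=\tfrac12H^*(b\partial_i)-\tfrac12(H^{-1})^*(b\partial_i)+(\partial_ig)\,b\partial_b .$$

The flows of the first two fields are conjugates of shears. The flow of the third is a commutator of a shear into $t$ with $b\mapsto2^tb$, where we first contract $t$ so that it stays bounded. Hence, up to a negligible error, $V$ is a sum of polynomially many fields whose flows we can realize for small times. Their $C^k$ norms are at most $KN^{c'(k+1)}$, uniformly in $E$.

For every $j$ there is a splitting formula, using each of these flows boundedly many times, which agrees with the flow of the sum to order $j$ in the time step [25]. Take the step $N^{-c''}$, with $c''$ so large that each further order gains a factor $N^{-1}$, and then take $j$ large. Since the flow of $V$ is tame, this gives the required precision. A partial composition consists of an approximate flow, part of one splitting step and part of one factor, which gives (5).

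If $V$ is independent of $N$, it may involve all $d$ coordinates, and the exponents above depend on $d$. We then run the argument with a small power of $N$ in place of $N$, which gives $c=1$. $\square$

## 3. A MAP THAT REPRODUCES ITSELF

**Constants.** Put $c_0=c(1)$, $\kappa=3c_0+3$ and $c_1=c(2\kappa)$, where we may assume $c_1\ge c_0$. Set

$$s_0=N^{-c_0},\quad s_1=N^{-c_1},\quad\varepsilon=\frac{s_0}N,\quad J=\frac N{\varepsilon s_1},\quad\eta=J^{-3},\quad\delta=J^{-7}.$$

Fix $\nu$ with $N^\nu\ge J^9$. All these exponents are absolute constants. In Section 4 we find an absolute exponent $C$, which determines $m$ and $r$. After that we fix $d$ and the objects independent of $N$, then $q$, and finally $N$.

**Registers.** The block $B_1$ contains *registers*, ordered as $\zeta_0\in\mathbb R$, then $\zeta_1,\dots,\zeta_{\nu+3}\in\mathbb C$, then $E$. All other coordinates of $\mathbb R^d$ are *plain*. They include $y_1,y_2$ and three further coordinates $\alpha,\beta,\sigma$ of $B_1$.

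The complex registers have pairwise coprime periods $p_l$. We take for $p_1=2\mu-1$ a large prime independent of $N$, for $p_2$ a prime in $[N^\kappa,2N^\kappa]$, and $p_3=9$. The other $\nu$ complex registers are *slow*, and their periods are distinct primes in $[N,2N]$ with product $P$. Put $H=p_1p_2$ and $p=9HP$.

Registers have *cells* $|u|\le8$. For $\zeta_0$ and $E$ there is one cell, and $u$ is the register itself. A complex register has $p_l$ cells, given by

$$\zeta_l=e^{2\pi it/p_l}\big(1-u/(Kp_l)\big)$$

with $K$ large. For a plain coordinate, $u$ is its deviation from the relevant multiple of $20$. A *bump* of a cell equals $1$ on $|u|\le5$ and is supported in $|u|<6$.

Each register carries a compactly supported vector field with the following properties.

- In each cell it points radially inward and vanishes exactly on $|u|\le1$, or on $|u|\le6$ in the case of $E$. Except for $E$, its time-one map sends each cell into $|u|\le2$.
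- Next to each cell, at $u=(10,0,\dots)$, there is a hyperbolic zero with one unstable direction, which we call a saddle. One unstable branch enters the cell. The other goes to a linear sink, the *rest point*. This is $0$ for complex registers and $(12,0,\dots)$ for the other two.
- Every orbit starting in $Q(21)$ enters a cell or converges to a saddle or to the rest point. The time-one map sends $Q(21)$ into $Q(19)$, and into the disc of radius $2$ for complex registers.

For $\zeta_l$, take $-\zeta_l/(Kp_l)$ on the disc of radius $3/2$. This field is almost constant in the coordinate $u$, and we insert the same cell and saddle at each root of unity. Thus the local pictures are uniform in $N$.

**Instructions.** Put $\xi=u/\varepsilon$. We apply Section 2 in the coordinates $\xi$, and keep the finitely many letters used by the generators, the $n_a$, the relator $\iota^-$ and the last part of Lemma 2.1, together with their inverses.

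An affine letter is one *instruction*. A quadratic letter $\exp V$ consists of $1/\varepsilon$ repetitions of the instruction $\exp\varepsilon V$. In the coordinates $u$, the fields of all these instructions have bounded coefficients. There are also four kinds of *special* instructions:

- (S1) add $\pm\delta$ to $\xi_{y_1}$;
- (S2) add $\pm\eta\xi_{y_1}$ to a coordinate of $\xi_E$;
- (S3) rotate $(\xi_{y_1},\xi_{y_2})$ by $\pm\pi/2$ times a coordinate of $\xi_E$;
- (S4) a radial inward flow of $E$, supported in $1<|E|<8$, which sends $Q(7)$ into $Q(2)$.

Except in (S4), each field is cut off between $|u|=3$ and $|u|=4$ in every register or plain coordinate it involves. In (S3) the cutoff in the rotating plane is rotationally symmetric. Fields that change $w$ are also multiplied by the bump of $E$. On any fixed bounded set of $\xi$ the cutoffs have no effect when $N$ is large.

An instruction is *internal* if it involves only $B_1$, as $\iota$ does, and *external* otherwise. Each instruction $a$ takes one *cycle* of $p_1$ steps. The steps perform $a,a^{-1},a,\dots,a^{-1},a$ if $a$ is external, and $\iota,\dots,\iota,a$ if it is internal.

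A *row* is a sequence of $p_2$ instructions, and a *section* has $P$ rows. The *program* has nine sections, hence $p$ steps. Write the time as

$$t=j+H(i+Pb),\qquad 0\le j<H,\quad0\le i<P,\quad0\le b<9 .$$

There will be a *table* $v_0,\dots,v_{P-1}$, with values in a finite set independent of $N$, such that $v_i$ records $i\bmod9$ and the $i$-th row of section $b$ is determined by $(b,v_i)$. Thus the operation at time $t$ is determined by $v_i$ and the residues of $t$ modulo $p_1,p_2,p_3$. We number the table values and the external instructions by positive integers.

**Gates.** A *gate* is the time-one map of a field that is compactly supported in the coordinates it involves. Quantities depending on a cell are extended by bumps. Shears and rotations are cut off beyond the range in which they are used. We need three auxiliary compositions of gates.

The map $U$ reads $j$ from the cells of $\zeta_1,\zeta_2$ and rotates each slow register by $-2\pi j/p_l$.

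The *pass* $T^\pm$ consists of $P$ *entries*, indexed by $i=0,\dots,P-1$. The $i$-th entry does the following:

1. for each slow register, it adds to $\alpha$ twenty times the bump of the cell at $1$;
2. it adds to $\beta$ the bump of $\alpha-20\nu$ times $\pm20v_i$;
3. it undoes the additions to $\alpha$;
4. it rotates each slow register by $-2\pi H/p_l$.

At most one entry changes $\beta$, and the rotations add up to the identity. At time $t$, the map $T^+U$ adds $20v_i$ to $\beta$, and $U^{-1}T^-$ undoes this.

The *hiding map* $\mathcal H$ reads $k=t\bmod p_1$ from $\zeta_1$. Put $\theta_k=\pi k/\mu$ for even $k$ and $\theta_k=\pi(k-1)/(\mu-1)$ for odd $k$. Put $m_l=(2r+3)^{l-1}$.

1. It rotates $\zeta_l$, $l\ge2$, by $m_l\theta_k-2\pi k/p_l$.
2. By finitely many fixed gates, it moves the $k$-th cell of $\zeta_1$, through a complex linear map, to $e^{i\theta_k}$ for even $k$ and to $e^{i\theta_k}/2$ for odd $k$.
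3. By $O(\log N)$ fixed gates, it multiplies all complex registers by $\varepsilon$ on the disc of radius $2$.

We take $\mu-1>(r+1)\sum m_l$.

**The map.** Let $F$ be the composition of the following gates, in this order. The constants $R_0\ll R_1\ll\lambda$ and $R=1000\lambda\ll L$ are independent of $N$.

- (F1) For $k=\log_2J,\dots,0$, apply $x\mapsto2^kg_0(2^{-k}x)$ to each coordinate. Here $g_0$ is a fixed odd gate, supported in $[-5R,5R]$, equal to the identity on $[-R,R]$, and sending $[-4R,4R]$ into $[-2R,2R]$.
- (F2) Apply the gate $\Theta$ described below. Then apply to each coordinate a fixed odd gate, supported in $[-3R_1,3R_1]$, equal to the identity on $[-20,20]$, and sending $[-2R_1,2R_1]$ into $[-21,21]$.
- (F3) Send each plain coordinate from $[-21,21]$ into $[-2,2]$ by an inward flow fixing $[-1,1]$. Then multiply it by $2^{-\psi(E)}$, where $0\le\psi\le1$, $\psi=0$ on $|E|\le7$ and $\psi=1$ on $8\le|E|\le21$.
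- (F4) Apply $\mathcal H^{-1}$ and the time-one maps of the registers. In order, contract each register after the first towards its rest point by the factor $100^{-(1-\chi)}$, where $\chi$ is the sum of the bumps of the preceding register. In each cell of each $\zeta_l$, multiply $u$ by $2^{-\psi(E)}$ on $|u|\le3$.
- (F5) Apply $U$ and $T^+$. If the current operation, read from $(\zeta_1,\zeta_2,\zeta_3,\beta)$, is external, add twenty times its number to $\sigma$. Apply $T^-$ and $U^{-1}$.
- (F6) Apply $\mathcal H$. For each external instruction, flow along its field times the bump of the corresponding value of $\sigma$. Apply $\mathcal H^{-1}$.
- (F7) Apply $U$ and $T^+$, and undo the addition to $\sigma$. For each internal instruction, flow along its field on those cells of $(\zeta_1,\zeta_2,\zeta_3,\beta)$ where it is the current operation. Apply $T^-$ and $U^{-1}$.
- (F8) Rotate each $\zeta_l$ by $2\pi/p_l$ and apply $\mathcal H$.

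The gates of (F1)–(F3) and the instruction gates of (F6) are *external*. All others involve only $B_1$ and are *internal*. Choose $R_0$ so that the gates of (F3)–(F8) are supported in $Q(R_0)$ in the coordinates they involve. Put $R_1=10dR_0$ and $o=(2R_0,\dots,2R_0)$.

To define $\Theta$, take a gradient-like field equal to $-x\log4$ near $0$ and outside the Euclidean ball of radius $3$. Let the spheres of radii $1$ and $2$ be invariant, the first repelling and the second attracting. Let each carry a north–south flow from the negative to the positive diagonal, and let the diagonal be invariant inside radius $2$. The zeros other than $0$ are a source $z_0$ and a saddle $z_1$ on the first sphere, and a saddle $z_2$ and a sink $z_3$ on the second. There are no saddle connections. Twist the field between radii $2$ and $3$ so that, beyond radius $3$, the curve $W^s(z_2)$ lies on an axis of $B_0$.

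Now dilate the picture by $\lambda$, keeping the names $z_i$. Cut the field off radially outside a ball containing $Q(3R)$. Near $0$, change its radial speed so that it vanishes on the ball of radius $R_1$, is at least as fast as before beyond radius $2R_1$, and in unit time sends the ball of radius $100dR_1$ into that of radius $2R_1$. Its time-one map is $\Theta$.

Put $Q=Q(4JR)$. Then $F$ embeds $Q$ in $Q(3R/5)$. If the registers, before hiding, are in the cells of time $t$ and $\xi$ is bounded, then $F$ advances $t$ by one and applies the current operation to $\xi$. If $|E|\ge8$, the steps (F5)–(F7) cancel on the range reached after (F4).

**The program.** Let $F^+$ be the copy of $F$ in which $B_{j+1}$ plays the role of $B_j$, cyclically for $1\le j\le m$. Its internal gates involve only $B_2$, and their fields vanish near $o$.

Apply Lemma 2.3 to every gate of $F^+$, after a dyadic rescaling of all coordinates in the case of (F1). External gates and the gates in entries are $1$-tame or independent of $N$, so their exponent is $c_0$. The others have exponent at most $c_1$.

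We perform the resulting moves in the coordinates $x=o+\xi/\delta$. Each generator $a$ is replaced by its *corrected* version $an_a$, and each special instruction $a$ by $a\iota^-$.

- Linear moves in $w$, and doublings, are words in the generators.
- After a signed permutation of $w$, a nonlinear move is the $1/\delta$-th power of a generator or of (S3), and a translation is (S1).
- To add a coordinate to $E$, we move it to $y_1$, multiply it by $1/\eta$, apply (S2), and restore it.

An entry is treated more cheaply. We first magnify $B_2$ by $\varepsilon/\delta$ and undo this at the end, so that nonlinear moves are $1/\varepsilon$-th powers. The whole entry then takes at most $KN^{c_0}\varepsilon^{-2}\ll p_2$ instructions. We put it in one row, completed by a fine relator with $Z\equiv0$ from Lemma 2.1. This row depends only on $v_i$ and the sign of the pass. The four passes fill sections $1,3,5,7$.

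The five remaining stretches of $F^+$ contain $O(\log N)$ gates. They are written in the even sections, with one corrected generator or special instruction per row. This takes at most $KN^{c_1}\delta^{-1}\log N\ll P$ rows. Rows and sections are completed at their beginning by fine relators with $Z\equiv0$.

The *last row* of the program is different. Put $\Delta=1/(\varepsilon\delta J)$. After the padding, the row multiplies $\xi$ by $\Delta$ using corrected doublings. It ends with (S4) followed by uncorrected halvings that divide $\xi$ by $\Delta$. The missing corrections are placed before this ending. For (S4) we insert $\iota^-$. For each halving $a$ we insert $n_a$, conjugated by the corrected version of the halvings that precede it. The row is the identity on $|x|\le2L$, and we count it as part of the last gate of $F^+$.

Finally, let $v_i$ list $i\bmod9$ and the $i$-th rows of the five even sections. There is no circularity. The number of possible rows is independent of $N$ and of the table. These rows determine all gates outside the passes, which determine the even sections, which determine the table.

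## 4. RENORMALIZATION

Each gate $G$ has a domain $D_G$, equal to $Q(2^kL)$ for the gates of scale $2^k$ in (F1) and to $Q(L)$ otherwise. A *perturbation* $X$ assigns a field $X_G$ on $D_G$ to each occurrence of a gate. Let $F_X$ be the composition of the maps $G\circ(\mathrm{id}+X_G)$.

For $k\in\{r,r+1\}$, let $\|X\|_k$ be the maximum of the weighted $C^k$ norms of the $X_G$. Each derivative has weight $s_0$, except that derivatives in $B_1$ have weight $s_1$ when $G$ is internal. Perturbations of $F^+$ are identified with those of $F$ by the shift of blocks.

Below, $C$ denotes exponents independent of $m,r,d,q$, and $A$ denotes exponents independent of $q$. Put $\rho=N^{-q/2}$.

The part of the program devoted to a gate $G$ of $F^+$ acts, in the coordinates $x$, by a map $\Phi_G=G\circ(\mathrm{id}+e_G)$ with $e_G=O(N^{A-q})$ in $C^{r+2}$. This part passes through at most $KN^C$ gates $G'$ of $F$. Let $\phi$ send $x$, in a neighborhood of $D_G$, to the position just before one of them. The first-order effect of $X$ on $\Phi_G$ is the sum of the fields $\phi^*X_{G'}$.

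**Lemma 4.1.** *Let $0\le l\le r$, and let $V$ be $X_{G'}$ minus its Taylor polynomial of degree less than $l$ at $\phi(o)$. Then $\|\phi^*V\|_k\le KN^{C-l}\|X_{G'}\|_k$. If $G$ is internal, $\phi$ is a product of maps of the separate blocks.*

*Proof.* Consider the position $\xi$ between corrected generators as a function of $x$. By (5) and the choice of $\delta$ and $\Delta$, its values and weighted derivatives are at most $Ks_1/N$. The only exception is the block $B_2$ during an entry, where the bound is $K/N$.

Inside a corrected generator this function is composed with maps having bounded derivatives. During an entry these maps respect the blocks. The passage from $\xi$ to the position before $G'$ has derivatives at most $K\varepsilon$, because all bumps are locally constant there.

Thus, in the weighted coordinates of $G$ and $G'$, the map $\phi-\phi(o)$ and its derivatives are at most $K/N$. The weighted derivatives of $(D\phi)^{-1}$ are at most $KN^C$. The estimate follows from Taylor's formula and the chain rule.

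For internal $G$ the program uses only fine words and (S4), which gives the last assertion. $\square$

Let $\pi_j$ be the projection which deletes the $B_j$-component of a field and sets the variables of $B_j$ to zero. These projections commute, and the image of $\pi_j$ consists of the fields not involving $B_j$. The *bad part* of $X$ consists of the fields $(1-\pi_1)X_G$ on internal gates. The rest of $X$ is its *good part*.

**Lemma 4.2.** *On any fixed bounded set of $\xi$, the first-order effect of the good part on a letter $a$ is an error $X_a$ as in Section 2, plus a remainder of $C^k$ norm at most $KN^{C-r}\|X\|_k$. The error is linear in $X$, has size at most $KN^C\|X\|_r$, and does not depend on when the letter is performed. Condition (2) holds, and special instructions also have error $X_\iota$.*

*Proof.* Consider a cycle starting at time $t_0$. On an internal gate the good part does not involve $B_1$, so its effect depends only on the instruction.

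At an external gate, $\alpha$ and $\beta$ are near $0$, the value of $\sigma$ is determined by the current operation, and the complex registers are hidden. All coordinates are therefore within $K\varepsilon=Ks_0/N$ of a point depending only on that operation. Replace $X_G$ by its Taylor polynomial of degree $r-1$ at this point. The remainder has the required size.

At step $t_0+j$, the hidden cell of $\zeta_l$ has angle $2\pi t_0/p_l+m_l\theta_j$. Pulled back to $\xi$, the Taylor polynomial is a trigonometric polynomial of degree at most $r$ in these angles. Sum over even $j$ and over odd $j$ separately. In each sum the operation and the starting value of $\xi$ are fixed, while $\theta_j$ runs over a regular polygon with $\mu$ or $\mu-1$ vertices. By the choice of $m_l$ and $\mu$, every nonconstant harmonic cancels. So the result does not depend on $t_0$.

A second Taylor expansion, now in $u=\varepsilon\xi$, gives a polynomial $X'$ of degree at most $r$, with a remainder of the same order. This is the error of the instruction.

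An internal instruction is performed after all external gates of its cycle. These gates see the same values as in an idle cycle, and the instruction preserves fields not involving $B_1$. So its error is $X_\iota$.

For a quadratic letter $\exp V$ the total is $\sum_{j<1/\varepsilon}(\exp j\varepsilon V)^*X'$. Let $\mathcal L_V$ be the Lie derivative. Truncate the formal series $\mathcal L_V(e^{\varepsilon\mathcal L_V}-1)^{-1}X'$ after $r+1$ terms to get a polynomial $X''$ of degree at most $2r$. Then $\int_0^\varepsilon(\exp sV)^*X''\,ds=X'+O(\varepsilon^{r+1}|X'|)$. The total therefore equals $\int_0^1(\exp sV)^*X''\,ds$ up to an admissible remainder. $\square$

Let $Y$ be the field given by Lemma 2.2 for these errors, written in the coordinates $x$. Let $\Phi_G^X$ be the map obtained in place of $\Phi_G$ when the program is run by $F_X$. Define $\mathcal RX$ by

$$(\mathrm{id}+Y)^{-1}\circ\Phi_G^X\circ(\mathrm{id}+Y)=G\circ\big(\mathrm{id}+(\mathcal RX)_G\big).$$

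Let $\Psi_X$ be the composition of the shift of blocks, the map $\mathrm{id}+Y$, and the chart $u=\varepsilon\delta(x-o)$ of the hidden cells of time $0$. Then

$$(6)\qquad F_X^p\circ\Psi_X=\Psi_X\circ F_{\mathcal RX}\quad\text{on }Q .$$

The *boxes* $F_X^t\Psi_X(Q)$, $0\le t<p$, are disjoint, since they lie in different products of cells.

**Proposition 4.3.** *For suitable absolute $m$ and $r$, and large $q$ and $N$, there are norms $[\![\cdot]\!]_k$ equivalent to $\|\cdot\|_k$ with the following property. The operator $\mathcal R$ maps $\mathcal B=\{[\![X]\!]_{r+1}\le\rho\}$ into $\frac12\mathcal B$, and is a contraction on $\mathcal B$ for $[\![\cdot]\!]_r$.*

*Proof.* Define the linear operator

$$(\mathcal LX)_G=\sum\phi^*X_{G'}-(\Phi_G^*Y-Y).$$

By Lemmas 2.2 and 4.2, the good part contributes $a^*Y-Y$ to each corrected generator, up to small remainders and terms vanishing to order $r+1$ at $\xi=0$. This also holds for corrected special instructions, since they preserve $Y$. Between corrected generators, $\xi$ and its weighted derivatives are at most $K/N$. The contributions telescope, including those of the last row. So the good part contributes at most $KN^{C-r}\|X\|_k$ to $\mathcal LX$.

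Put $b_0(X)=\|X\|_k$, and for $1\le j\le m$ put

$$b_j(X)=\max_{G\text{ internal}}\|(1-\pi_1)\cdots(1-\pi_j)X_G\|_k .$$

We claim that, provided $r\ge m$,

$$(7)\qquad b_j(\mathcal LX)\le KN^{C-j}b_{j+1}(X)+KN^{C-r}b_0(X),\qquad0\le j<m .$$

For $j=0$ this is Lemma 4.1 with $l=0$. For $j\ge1$ we must apply $(1-\pi_2)\cdots(1-\pi_{j+1})$ to the pull-back of the bad part to an internal gate of $F^+$. Since $\phi$ is a product map, this operation kills every field that fails to involve one of $B_2,\dots,B_{j+1}$.

So we may replace the bad part by $(1-\pi_1)\cdots(1-\pi_{j+1})X_{G'}$. We may also discard its Taylor polynomial of degree less than $j-1$, because each monomial field in it involves at most $j-1$ blocks. Lemma 4.1 now gives (7), after increasing $C$ by one.

For the nonlinear terms, write $\Phi_G^X$ as $\Phi_G$ composed with the maps

$$\mathrm{id}+z=\phi^{-1}\circ(\mathrm{id}+X_{G'})\circ\phi .$$

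Suppose $\|X\|_{r+1}\le\rho$. Then $z=\phi^*X_{G'}+O(N^A\rho^2)$. By Lemma 4.1, $z$ is the sum of a field of size $O(N^A\rho)$ in $C^{r+2}$ and one of weighted $C^{r+1}$ norm $O(N^{C-r}\rho+N^A\rho^2)$.

Composing with a map $O(N^A\rho)$-close to the identity changes the first field by a quadratic amount, and at most doubles the norm of the second. The conjugation by the polynomial map $\mathrm{id}+Y$ is treated in the same way. Hence $\mathcal RX=e+\mathcal LX+\mathcal Q(X)$, where

$$\|\mathcal Q(X)\|_{r+1}\le K(N^{C-r}+N^A\rho)\rho,\qquad \|\mathcal Q(X)-\mathcal Q(X')\|_r\le K(N^{C-r}+N^A\rho)\|X-X'\|_r .$$

The second estimate follows by changing one factor at a time. The extra derivative is used when the same $z$ is evaluated at two nearby points.

Fix an integer $C$ valid in all these estimates. Put

$$m=2C+3,\qquad\gamma_j=j(C+1)-\tfrac12j(j-1),\qquad r=m+C+\max_{j\le m}\gamma_j,$$

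and $[\![X]\!]_k=\max_{j<m}N^{\gamma_j}b_j(X)$. We have $\gamma_0=\gamma_m=0$, $\gamma_j+C-j=\gamma_{j+1}-1$ and $b_m\le2^mb_0$. So (7) gives $[\![\mathcal LX]\!]_k\le(K/N)[\![X]\!]_k$. The proposition follows by taking $q$ large and then $N$ large. $\square$

Consequently the smooth perturbations $\mathcal R^j(0)$ converge in $C^r$ to a fixed point $X_*$, which satisfies (6). Write $F_*$ and $\Psi_*$ for the corresponding maps.

For $X\in\mathcal B$ and for $X_*$, iterating (6) gives nested cycles of $p^k$ boxes. Their diameters tend to zero. Indeed, in the coordinates $u$, each map $F_X^t\Psi_X$ is $K/N$-Lipschitz on each set $\{|u|\le K\varepsilon\}$ containing a box of $F_{\mathcal RX}$. This follows from (5) and the magnifications used in the program.

## 5. PROOFS OF MAIN RESULTS

We first describe $F_*$ away from its boxes. Errors of size $N^A\rho$ are negligible on all the scales of the construction. Hyperbolic fixed points of $\Theta$ and their continuations have the same names.

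**Lemma 5.1.** *Every orbit of $F_*$ in $Q$ enters a box or converges to one of finitely many hyperbolic periodic orbits. The unstable manifold of each saddle among these, minus the saddle orbit, lies in basins of sinks. The only possible exception is the branch that enters the cell of $E$.*

*Proof.* The gates after $\Theta$ move each coordinate by at most $7R_1$ in total. Near the points $z_i$, each of them is the identity up to negligible $C^1$ errors. On the scale $\lambda\gg R_1$, the map $F_*$ on $Q(R)$ is thus a $C^0$ small perturbation of a fixed gradient-like map, and a $C^1$ small one near the $z_i$.

Hence each orbit converges to some $z_i$ or is trapped in the ball of radius $R_1$. The set $W^u(z_2)\setminus\{z_2\}$ and the outer branch of $W^u(z_1)$ lie in the basin of $z_3$.

For a trapped orbit, examine the registers in order, before hiding. Suppose that all registers preceding a given one stay in their cells. Outside its own cells, the given register then follows its time-one map and rotation, up to negligible errors. Its cells are trapping. So it enters a cell, approaches its rest point, or stays near its cycle of saddles.

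Suppose that some register never enters a cell, and take the first such. By (F4), all later registers approach their rest points. Thus eventually $|E|>8$, no instruction acts, and the plain coordinates and the earlier cell coordinates are halved at each step. The orbit stays near a periodic orbit of $F$.

Near that orbit, $F$ is a product of contractions with at most one saddle, with rates at least $N^{-A}$ per step. Its partial compositions have $C^2$ norms at most $N^A$ there, since a partial pass is a rotation followed by shears with at most one active entry. So the periodic orbit has a hyperbolic continuation, and our orbit converges to it.

Along the unstable manifold of such a saddle, the later registers stay near their rest points, while the given register goes to its rest point or into a cell. The limit is a sink, unless the register is $E$ and it enters its cell.

The inner branch of $W^u(z_1)$ follows the positive diagonal until it reaches $Q(R_0+1)$. From then on $\zeta_0\ge11$, so this branch also converges to a sink.

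Finally, suppose that all registers enter cells. By the Chinese remainder theorem the cells determine a time modulo $p$, and the program runs. Eventually $|E|\le7$. At the end of the next last row, (S4) and the uncorrected halvings give $|u|\le3/\Delta$, that is, $|x-o|\le3J$. So the orbit enters $\Psi_*(Q)$. $\square$

The remaining branch crosses the region where the instructions are cut off, and where relators need not act as the identity. This is the reason for the special treatment of $E$.

**Lemma 5.2.** *The exceptional branch lies in the basin of the orbit of $\Psi_*(z_3)$.*

*Proof.* Along this branch all the $\zeta_l$ lie in cells. Observe it at times divisible by $p$, using $x=o+\xi/\delta$. Near the saddle it lies in

$$\mathcal C=\{|\xi_E|\ge1\}\cup\{|x_w|\le4JR,\ |x_E|\ge R/2\}.$$

By the proof of Lemma 5.1 it enters the boxes, and by (6) it then leaves $\mathcal C$. So it suffices to show that after $p$ steps a point of $\mathcal C$ lies in $\mathcal C$ or in the required basin.

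Apart from (S2) and negligible errors, $E$ evolves by injective maps that do not depend on $w$. On any fixed bounded set of $\xi_E$, a corrected generator acts on $E$ as the generator does, and a relator acts as the identity. Following the orbit backwards, we get:

$(\ast)$ if $\xi_E$ ends in such a set, then it started negligibly close to the exact preimage, whatever happens to $w$.

The same holds for the last row on $\{|x_E|\le R\}$.

Suppose first that $|\xi_E|\ge1$. Only external gates of $F^+$ involve $E$, so (S2) is used at most $N^{c_0+1}$ times. Each use changes $\xi_E$ by at most $4\eta/\varepsilon$, at a moment when $E$ has been temporarily contracted by a factor at most $KJ$. Since $N^{c_0+1}J\eta/\varepsilon\to0$, property $(\ast)$ gives $|\xi_E|\ge1/2$ before the last row.

Suppose next that $|\xi_E|<1$. Then $\xi$ stays bounded, and by Lemma 2.3 the gates of $F^+$ act through their periodic extensions, up to negligible errors. In particular (F1) brings $x_w$ into $Q(2R)$, up to such errors.

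If $|x_E|\ge2^kL$ at a gate of scale $2^k$, where $k=0$ after (F1), the remaining gates move $x_E$ by at most $K2^k$. This $K$ is independent of $L$. For large $L$ we get $|x_E|\ge R$ before the last row.

Otherwise the true gates act. The gates of (F1) keep $x_E$ outside the interior of $Q(R/2)$. Then $\Theta$ multiplies $x$ by a factor at least $1/4$, and exactly $1/4$ if $|x|\le3R$. The later gates move each coordinate by at most $7R_1$.

In all cases, just before the last row, either $|x_E|\ge2R/3$ or $x$ lies in

$$\{|x|\le4R/5,\ |x_E|\ge R/10\}.$$

This compact set is outside the attracting sphere and away from the axis containing $W^s(z_2)$. For large $\lambda$, a neighborhood of it lies in the basin of $z_3$. The last row is negligibly close to the identity there, so this alternative gives the required basin.

If $|x_E|\ge2R/3$, property $(\ast)$ gives $|x_E|\ge R/2$ after the last row. If $|E|\le9/2$ when the uncorrected halvings begin, they act fully on $w$, and $|x_w|\le4JR$ at the end. If not, they do not move $E$, and $|\xi_E|\ge1$ at the end. Either way the point is back in $\mathcal C$. $\square$

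We shall use three known facts.

- If all forward orbits of a diffeomorphism of a closed manifold converge to finitely many hyperbolic periodic orbits without cycles, these orbits form its nonwandering set [17].
- A Morse–Smale diffeomorphism is conjugate to every $C^1$ nearby diffeomorphism by a homeomorphism close to the identity, and the nearby diffeomorphisms are Morse–Smale [20, 23].
- Given a compact subset of a closed manifold and a neighborhood of it, every homeomorphism close enough to the identity agrees on the subset with one that is close to the identity and supported in the neighborhood [10].

*Proof of Theorem A.* Take $d_0=m|B_1|+3$ and $r_0=r+1$. Extra dimensions are put in $B_0$.

Choose a Morse–Smale diffeomorphism of $M$ with a fixed sink near which it is a positive homothety. By the disc theorem we can modify it in the basin of this sink so that it equals $F_*$ on a copy of $Q$, and every orbit of the basin enters $Q$. A small perturbation outside $Q$ makes the old unstable manifolds transverse to $W^s(z_2)$. Call the result $f_*$.

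Let $g$ be $C^1$ close to $f_*$ and equal to $F_X$ on $Q$, where $X\in\mathcal B$ is $C^r$ close to $X_*$. By Proposition 4.3, all the $\mathcal R^kX$ are uniformly close to $X_*$. We show that $g$ is conjugate to $f_*$.

Let $D$ be the Euclidean ball of radius $3\lambda/2$. Then $F_*(D)$ contains $D$ in its interior, and the boxes are trapped inside $D$. The copy of $D$ in the chart of depth $k$ defines a repeller $\Gamma_k$: the orbits of the points whose forward returns never leave that copy. Let $W_k$ be its basin of repulsion. Then $W_{k+1}\subset\Gamma_k\subset W_k$. Put

$$\Lambda=\bigcap_k\Gamma_k,\qquad U_{-1}=M\setminus\Gamma_0,\qquad U_k=W_k\setminus\Gamma_{k+1}.$$

The invariant open sets $U_k$ cover $M\setminus\Lambda$. They overlap only in the sets $O_k=U_{k-1}\cap U_k=W_k\setminus\Gamma_k$.

We cap the return dynamics on $U_k$ to obtain a diffeomorphism of the sphere. Extend $F_*|D$ so that the exterior of $D$ lies in the basin of one sink. Alter the return map inside $\Psi_*(D)$, keeping it near the boundary, so that only a source remains there. Both changes use the disc theorem and a strong compression inside a ball, and both can be made $C^1$ continuously in $X$.

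By Lemmas 5.1 and 5.2, the capped map has finitely many hyperbolic limit orbits and no saddle connections. So it is Morse–Smale. The map obtained by capping $U_{-1}$ with a source is Morse–Smale too.

There are only two models, and the corresponding maps for $g$ are uniformly $C^1$ close to them. Removing the caps and transporting by the dynamics, we get conjugacies

$$h_k:U_k(f_*)\to U_k(g),\qquad k\ge-1 .$$

In the chart of depth $k$, both $h_{k-1}$ and $h_k$ are as close to the identity as we wish on a neighborhood of a fundamental domain of $O_k$, uniformly in $k$.

The orbit space $O_k/f_*$ is a closed manifold independent of $k$. The traces of $W^u(z_1)$ and $W^s(z_2)$ in it are disjoint compact sets. Every orbit off the first trace comes from $z_0$, and every orbit off the second goes to $z_3$.

The map $h_{k-1}^{-1}h_k$ induces a homeomorphism of the orbit space close to the identity. By the third fact above, we obtain a conjugacy $h$ on $O_k$ equal to $h_k$ near the first trace and to $h_{k-1}$ near the second. Off the overlaps put $h=h_k$.

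The map $h$ differs from $h_{k-1}$ only on a compact family of orbits in the basin of $z_3$, and by a bounded shift in time. In $U_{k-1}\setminus O_k$ these orbits accumulate only on that sink. So $h$ and its inverse are continuous on that side of $O_k$. The same argument with the source $z_0$ applies on the other side. Thus $h$ is a conjugacy off $\Lambda$.

It sends the points of $\Gamma_k\setminus\Lambda$ in each box of depth $k$ into the corresponding box of $g$. Since the diameters of the boxes tend to zero for both maps, $h$ extends to a conjugacy on $M$. The nested cycles of boxes also show that $\Lambda$ is the $p$-adic adding machine. Every periodic point of $g$ lies in some $U_k(g)$, so it is hyperbolic.

Now take $X=\mathcal R^j(0)$ with $j$ large. Choose a $C^\infty$ diffeomorphism $f$, $C^1$ close to $f_*$ and equal to $F_X$ near $Q$. A diffeomorphism $C^{r+1}$ close to $f$ has the form $F_{X'}$ on $Q$, with $X'$ close to $X$ in $C^{r+1}$: put the whole difference in the first gate. Since $X\in\frac12\mathcal B$, we have $X'\in\mathcal B$. So this diffeomorphism and $f$ are both conjugate to $f_*$, which proves (a).

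The copies of $z_3$ are infinitely many sinks. An orbit segment in $\Lambda$ of length less than $p^k$ decomposes into $O(k)$ steps of the maps $F_{\mathcal R^iX}$, $i\le k$, and $O(k)$ changes of chart between consecutive depths. These maps and their inverses have uniformly bounded derivatives. Hence $\|df^{\pm n}\|$ grows at most polynomially on $\Lambda$, and all Lyapunov exponents there vanish. This proves (b). $\square$

## 6. FINAL REMARKS

We close with three comments on the scope of the theorem.

**Dimension and regularity.** The constants $d_0$ and $r_0$ are absolute but very large, and we have not computed them. Both are used in (7): an error must involve many blocks to survive, and we need enough derivatives to see that it is then small. Our argument does not decide the conjectures on surfaces or for $r=2$.

**The $C^1$ topology.** By Mañé's theorem, $f$ is not $C^1$ structurally stable. A $C^1$ small perturbation can change the derivative independently at different visits to a gate. A $C^r$ small one acts at all these visits through almost the same polynomial, and Lemma 2.2 relies on this.

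**Total probability.** The map $f$ has exactly one ergodic measure that is not carried by a hyperbolic periodic orbit. Thus the hypothesis of [1], hyperbolicity on a set of total probability, can fail at a single ergodic measure in a way that no $C^{r_0}$ small perturbation removes.

## REFERENCES

[1] J. F. Alves, V. Araújo, B. Saussol, *On the uniform hyperbolicity of some nonuniformly hyperbolic systems*, Proc. Amer. Math. Soc. 131 (2003).

[2] E. Andersén, L. Lempert, *On the group of holomorphic automorphisms of $\mathbb C^n$*, Invent. Math. 110 (1992).

[3] N. Aoki, *The set of Axiom A diffeomorphisms with no cycles*, Bol. Soc. Brasil. Mat. 23 (1992).

[4] M. Ben-Or, R. Cleve, *Computing algebraic formulas using a constant number of registers*, SIAM J. Comput. 21 (1992).

[5] P. Berger, *Generic family with robustly infinitely many sinks*, Invent. Math. 205 (2016).

[6] R. Bowen, J. Franks, *The periodic points of maps of the disk and the interval*, Topology 15 (1976).

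[7] Y. Cao, *Non-zero Lyapunov exponents and uniform hyperbolicity*, Nonlinearity 16 (2003).

[8] K. Drach, L. Staresinic, S. van Strien, *Characterisation of stability for interval translation maps*, arXiv:2605.00190.

[9] B. Durand, A. Romashchenko, A. Shen, *Fixed-point tile sets and their applications*, J. Comput. System Sci. 78 (2012).

[10] R. Edwards, R. Kirby, *Deformations of spaces of imbeddings*, Ann. of Math. 93 (1971).

[11] P. Gács, *Reliable cellular automata with self-organization*, J. Stat. Phys. 103 (2001).

[12] J.-M. Gambaudo, S. van Strien, C. Tresser, *Hénon-like maps with strange attractors: there exist $C^\infty$ Kupka–Smale diffeomorphisms on $S^2$ with neither sinks nor sources*, Nonlinearity 2 (1989).

[13] S. Hayashi, *Diffeomorphisms in $\mathcal F^1(M)$ satisfy Axiom A*, Ergodic Theory Dynam. Systems 12 (1992).

[14] K. Khodjasteh, L. Viola, *Dynamically error-corrected gates for universal quantum computation*, Phys. Rev. Lett. 102 (2009).

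[15] O. Kozlovski, W. Shen, S. van Strien, *Density of hyperbolicity in dimension one*, Ann. of Math. 166 (2007).

[16] R. Mañé, *A proof of the $C^1$ stability conjecture*, Publ. Math. IHÉS 66 (1988).

[17] S. Newhouse, *Hyperbolic limit sets*, Trans. Amer. Math. Soc. 167 (1972).

[18] S. Newhouse, *Diffeomorphisms with infinitely many sinks*, Topology 13 (1974).

[19] J. Palis, *On the $C^1$ $\Omega$-stability conjecture*, Publ. Math. IHÉS 66 (1988).

[20] J. Palis, S. Smale, *Structural stability theorems*, Proc. Sympos. Pure Math. 14 (1970).

[21] E. Pujals, *Some simple questions related to the $C^r$ stability conjecture*, Nonlinearity 21 (2008).

[22] J. Robbin, *A structural stability theorem*, Ann. of Math. 94 (1971).

[23] C. Robinson, *Structural stability of $C^1$ diffeomorphisms*, J. Differential Equations 22 (1976).

[24] D. Turaev, *Maps close to identity and universal maps in the Newhouse domain*, Comm. Math. Phys. 335 (2015).

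[25] H. Yoshida, *Construction of higher order symplectic integrators*, Phys. Lett. A 150 (1990).
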